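\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\bbR{\mathbb{R}}
\def\B{B^n_2}
\def\Sp{S^{n-1}}
\def\e{\varepsilon}
\def\Hel{\operatorname{Hel}}
\def\Ks{\mathcal{K}_*}
\def\pf{\vskip 1mm\noindent{\bf Proof.} }
\def\epf{\hfill$\Box$\vskip 2mm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{Optimal stability of inequalities for general mixed affine surface areas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove stability estimates of optimal order for the affine isoperimetric
inequality for general mixed affine surface areas, in every dimension and
without smoothness or symmetry assumptions. We also determine when ellipsoids
are the only extremal bodies. As special cases, we obtain the optimal
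Banach--Mazur stability of the Blaschke--Santal\'o inequality and of the $L_p$
affine isoperimetric inequalities for all $p>-n$, $p\neq0$.
\end{abstract}

\section{Introduction}

An affine isoperimetric inequality typically singles out ellipsoids among convex
bodies. The associated stability problem asks how far from an ellipsoid an almost
extremal body can be. The two basic examples are the Blaschke--Santal\'o
inequality and the inequality for Blaschke's affine surface area. The latter was
extended to $L_p$ affine surface areas in \cite{Lu,WY}, to mixed $p$-affine
surface areas in \cite{Lu,WY2}, to $L_\phi$-affine surface areas by Ludwig
\cite{Lud}, and to general mixed affine surface areas by Ye \cite{Ye}.

\vskip 1mm Let $n\ge2$, let $\B$ be the Euclidean unit ball, and let $\sigma$ be
the surface measure on $\Sp$. For a convex body $K$ with the origin in its
interior, $|K|$, $K^\circ$, $h_K$ and $\rho_K$ denote its volume, polar body,
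support function and radial function, and $B_K$ is the origin-symmetric ball of
volume $|K|$. The curvature function $f_K$ is the density of the absolutely
continuous part of the surface area measure $S_K$. The class $Conc(0,\infty)$
consists of the positive constants and of the concave functions
$\phi:(0,\infty)\to(0,\infty)$ with $\phi(0+)=0$ and $\phi(t)/t\to0$ as
$t\to\infty$. For $\phi_i\in Conc(0,\infty)$, the general mixed $L_\phi$-affine
surface area is
$$as(\phi_1,K_1;\cdots;\phi_n,K_n)=\int_{\Sp}\prod_{i=1}^n
\bigg[\phi_i\bigg(\frac1{f_{K_i}h_{K_i}^{n+1}}\bigg)h_{K_i}f_{K_i}\bigg]^{\frac1n}d\sigma ,$$
where the $i$-th factor is $0$ if $f_{K_i}=0$. Ye's affine isoperimetric
inequality \cite[Theorem 3.2]{Ye} says that the \emph{deficit}
\begin{equation}\label{deficit}
\e=1-\frac{as(\phi_1,K_1;\cdots;\phi_n,K_n)}{as(\phi_1,B_{K_1};\cdots;\phi_n,B_{K_n})}
\end{equation}
is nonnegative for bodies of class $C^2_+$ with centroid at the origin, and
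vanishes if they are dilates of one ellipsoid. Our aim is to find the best
possible lower bound for $\e$.

\vskip 1mm The earlier stability results that we know of concern a single body.
They bound $\log d_{BM}(K,\B)$, where $d_{BM}$ is the Banach--Mazur distance, by
a power of the deficit in the Blaschke--Santal\'o or the affine isoperimetric
inequality. For $n\ge3$, and up to logarithmic factors, B\"or\"oczky \cite{Bo}
obtained the exponent $\frac1{6n}$, and Ball and B\"or\"oczky \cite{BB} obtained
$\frac1{3(n+1)}$. Caglar and Werner \cite{CW} carried this over to $L_p$ affine
surface areas. In the plane, Ivaki \cite{Iv} obtained $\frac12$ for symmetric
bodies and $\frac14$ in general. Recently B\"or\"oczky, Patsalos and Saroglou
\cite{BPS} proved, for symmetric bodies, the stability of the Blaschke--Santal\'o
inequality in the symmetric difference metric with the optimal exponent
$\frac12$. For such bodies this gives the Banach--Mazur exponent $\frac1{n+1}$ in
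both inequalities. In the other direction, a ball with two caps removed shows that
the exponent cannot exceed $\frac2{n+1}$ for the volume product \cite{Bo}, or
$\frac2{n-1}$ for affine surface areas \cite{CW}.

\vskip 1mm We show that these two values are attained exactly when $n\ge4$ and
$n\ge6$ respectively, and we find the right order in the remaining dimensions.
For $0<t\le1$ let
$$\Theta_m(t)=\begin{cases}t^{1/2},& 2\le m\le4,\\ \big(t\log(e/t)\big)^{1/2},& m=5,\\
t^{2/(m-1)},& m\ge6,\end{cases}$$
and put $\Theta_m(0)=0$ and $\Theta_m(t)=1$ for $t>1$. Then $\Theta_m$ is
nondecreasing, and $\Theta_m(At)\le A\Theta_m(t)$ for $A\ge1$.

\vskip 1mm Let $\Ks$ be the class of all convex bodies whose centroid or
Santal\'o point is at the origin. Write $\hat K$ for the dilate of $K$ of volume
$|\B|$, and $\mathcal E$ for the set of origin-symmetric ellipsoids of volume
$|\B|$. The distance of $K_1,\dots,K_n$ from the dilates of a common ellipsoid is
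$$\delta=\inf\big\{s\ge0:\ \text{there is }E\in\mathcal E\text{ with }
e^{-s}E\subset\hat K_i\subset e^{s}E\text{ for all }i\big\}.$$
In particular $\log d_{BM}(K_i,\B)\le2\delta$. Put $t_i=(|\B|/|K_i|)^2$ and
$\hat\phi_i(s)=\phi_i(t_is)/\phi_i(t_i)$, and choose $b_i\in[0,1]$ and
$\lambda_i\ge0$ such that
\begin{equation}\label{tangent}
\hat\phi_i(s)\le1+b_i(s-1)-\lambda_i(\sqrt s-1)^2\qquad\text{for all }s>0 .
\end{equation}
By concavity this is always possible with $\lambda_i=0$. Set
\begin{equation}\label{bgamma}
b=\max_ib_i,\qquad\gamma=\max_i\lambda_i\cdot\min_i(1-b_i)^2 .
\end{equation}
We have $b>0$ as soon as one $\phi_i$ is strictly increasing. For
$\phi_i(t)=t^{p_i/(n+p_i)}$, with $p_i\ge0$ not all zero, one can take $\gamma>0$
depending only on $n$ and the $p_i$ (see Section \ref{sec:deficit}).

\vskip 2mm\noindent{\bf Theorem \ref{main}} {\em There are $c,C>0$, depending
only on $n$, such that the following holds for all $K_i\in\Ks$ and
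$\phi_i\in Conc(0,\infty)$.

\noindent (i) If $b>0$ and $\e\le cb$, then $\delta\le C\,\Theta_{n+2}(\e/b)$,
and some $E\in\mathcal E$ satisfies $|\hat K_i\triangle E|\le C\sqrt{\e/b}$ for
all $i$.

\noindent (ii) If $\gamma>0$ and $\e\le c\gamma$, then
$\delta\le C\,\Theta_n(\e/\gamma)$.}

\vskip 2mm Both $\Theta_{n+2}$ in (i) and $\Theta_n$ in (ii) are optimal for every
$n$ (Theorem \ref{optimal}). Under a mild regularity condition on the $\phi_i$ we
also determine the size of the deficit of every tuple: if $\gamma>0$, it is
comparable to the squared Hellinger distance of the cone-volume measures from that
of a common ellipsoid (Theorem \ref{twosided}). Theorem \ref{equality} identifies
the $\phi_i$ for which Ye's sufficient condition for equality is necessary. For one
body we get the following, where $as_p$ is the $L_p$ affine surface area.

\vskip 2mm\noindent{\bf Corollary \ref{single}} {\em Let $K\in\Ks$.

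\noindent (i) If $|K||K^\circ|=(1-\e)|\B|^2$, then
$\log d_{BM}(K,\B)\le C_n\Theta_{n+2}(\e)$, and
$|\hat K\triangle E|\le C_n\sqrt\e$ for some $E\in\mathcal E$.

\noindent (ii) If $p>-n$, $p\ne0$ and $|as_p(K)/as_p(B_K)-1|\le\e$, then
$\log d_{BM}(K,\B)\le C_{n,p}\Theta_n(\e)$.}

\vskip 2mm These orders are optimal as well. For $p=1$, part (ii) applies to every
convex body, by translation invariance. We do not track the dependence of the
constants on $n$; one step of the proof uses compactness.

\vskip 1mm Section 2 expresses the deficit through cone measures. Section 3
contains the stability inequalities, and Section 4 treats optimality and the
equality cases.

\section{General mixed affine surface areas and cone measures}

We refer to \cite{Sch} for standard facts on convex bodies. Let
$\omega=\sigma/(n|\B|)$ be the uniform probability measure on $\Sp$. Integrals and
norms refer to $\omega$ unless another measure is shown. The operators $\nabla$
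and $\Delta$ are those of the sphere, and
$\|g\|_{H^k}^2=\sum_{l\le k}\|\nabla^lg\|_2^2$. A convex body $K$ is
\emph{$R$-round} if $R^{-1}\B\subset K\subset R\B$. The letters $c,C$ denote
positive constants that depend only on $n$, and on $R$ in statements about
$R$-round bodies. In all applications $R$ depends only on $n$. We write
$$D(K)=1-|K||K^\circ|/|\B|^2 .$$
The Blaschke--Santal\'o inequality states that $D(K)\ge0$ for $K\in\Ks$, with
equality only for origin-symmetric ellipsoids.

\subsection{Cone measures and the distance from the ball}

For finite measures $\mu,\mu'$ on $\Sp$ with densities $g,g'$ with respect to some
measure $\pi$, let $\Hel(\mu,\mu')=\int(\sqrt g-\sqrt{g'})^2d\pi$. This does not
depend on $\pi$, and $\sqrt{\Hel}$ is a metric, the Hellinger distance. From
$g-g'=2\sqrt g(\sqrt g-\sqrt{g'})-(\sqrt g-\sqrt{g'})^2$ we get, for bounded Borel
functions $F$,
\begin{equation}\label{hel}
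\Big|\int F\,d\mu-\int F\,d\mu'\Big|\le2\|F\|_{L^2(\mu)}\sqrt{\Hel(\mu,\mu')}
+\sup|F|\,\Hel(\mu,\mu').
\end{equation}
To a convex body $K$ with the origin in its interior we attach
$$V_K=\frac{h_KS_K}{n|\B|},\qquad U_K=h_K^{-n}\omega,\qquad
\mu_K^\beta=(1-\beta)V_K+\beta U_K\quad(0\le\beta\le1).$$
The cone-volume measure $V_K$ has mass $|K|/|\B|$, and $U_K$ has mass
$|K^\circ|/|\B|$. For $T\in SL(n)$, the measures $V_{TK},U_{TK}$ are the images of
$V_K,U_K$ under $x\mapsto T^{-t}x/|T^{-t}x|$. The description of affine surface
areas as divergences between these two measures is due to Werner \cite{We}. We use
$$Q(K)=\Hel(V_K,U_K)=\frac{|K|+|K^\circ|-\frac2n\,as_n(K)}{|\B|},\qquad
as_n(K)=\int_{\Sp}f_K^{\frac12}h_K^{\frac{1-n}2}d\sigma .$$
Hug \cite{H1,H2} proved that $as_n(K)=as_n(K^\circ)$ for every such $K$; see also
\cite[Theorems 4 and 5]{Lud}. Hence
\begin{equation}\label{Qdual}Q(K^\circ)=Q(K).\end{equation}

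Next let $u_K=\log h_K$ and $v_K=\log\rho_K$, so that $u_K\ge v_K$, and put
$$G(K)=\int(u_K-v_K),\qquad N(K)=G(K)+\|u_K\|_2^2+\|v_K\|_2^2 .$$
Since $u_{K^\circ}=-v_K$, both $G$ and $N$ are invariant under polarity.

\begin{lemma}\label{gradient}
Let $K$ be $R$-round. Then
\begin{equation}\label{grad}\|\nabla u_K\|_2^2+\|\nabla v_K\|_2^2\le C\,G(K).\end{equation}
If moreover $K\in\Ks$ and $|K|=|\B|$, then
\begin{gather}
D(K)=\int(h_K^n-\rho_K^n)-\int(h_K^n+h_K^{-n}-2),\label{identity}\\
D(K)\le C\,G(K),\qquad N(K)\le C\big(D(K)+\|u_K\|_2^2\big).\label{DN}
\end{gather}
\end{lemma}

\pf The formula for the mixed volume $V(K,K,\B,\dots,\B)$, the Alexandrov--Fenchel
inequality and Jensen's inequality give
$$\int\Big(h_K^2-\frac{|\nabla h_K|^2}{n-1}\Big)=\frac{V(K,K,\B,\dots,\B)}{|\B|}
\ge\Big(\frac{|K|}{|\B|}\Big)^{\frac2n}=\Big(\int\rho_K^n\Big)^{\frac2n}\ge\int\rho_K^2 .$$
Thus $\|\nabla h_K\|_2^2\le(n-1)\int(h_K^2-\rho_K^2)\le CG(K)$. This estimate for
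$K$ and $K^\circ$ yields (\ref{grad}). Formula (\ref{identity}) follows from
$\int\rho_K^n=1$ and $\int h_K^{-n}=1-D(K)$. Its two integrals are comparable to
$G(K)$ and $\|u_K\|_2^2$, respectively. Together with
$\|v_K\|_2^2\le\|u_K\|_2^2+CG(K)$, this gives (\ref{DN}).\epf

For almost every $x\in\Sp$, the outer unit normal of $K$ at $\rho_K(x)x$ is
$\nu_K(x)=(x-\nabla v_K)/|x-\nabla v_K|$. Therefore
\begin{equation}\label{normal}
|\nu_K(x)-x|\le|\nabla v_K(x)|,\qquad
u_K(\nu_K(x))=v_K(x)-\tfrac12\log\big(1+|\nabla v_K(x)|^2\big).
\end{equation}
In polar coordinates, for bounded Borel $F$,
\begin{equation}\label{polar}\int F\,dV_K=\int(F\circ\nu_K)\,\rho_K^n .\end{equation}

\subsection{Decomposition of the deficit}\label{sec:deficit}

Letting $s\to0$ and $s\to\infty$ in (\ref{tangent}) shows that
$\lambda_i\le\min\{b_i,1-b_i\}$. In particular $\gamma\le b$. If $\phi_i(t)=t^r$
with $0\le r<1$, then (\ref{tangent}) holds with $b_i=r$ and
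$\lambda_i=\min\{r,1-r\}$, by the arithmetic-geometric mean inequality. More
generally, one can take $\lambda_i>0$ whenever $\phi_i$ is $C^2$ near $t_i$ and
$\phi_i''(t_i)<0$. Indeed, the convex function $1+b_i(s-1)-\hat\phi_i(s)$ is then
at least a positive multiple of $\min\{(s-1)^2,|s-1|\}\ge(\sqrt s-1)^2$.

\vskip 1mm Define
$$\xi_i=h_{\hat K_i}f_{\hat K_i},\qquad\zeta_i=h_{\hat K_i}^{-n},\qquad
w_i=\xi_i\,\hat\phi_i(\zeta_i/\xi_i),\qquad\mu_i=\mu^{b_i}_{\hat K_i},$$
with $w_i=0$ where $\xi_i=0$. By scaling, (\ref{deficit}) becomes
\begin{equation}\label{normalized}1-\e=\int(w_1\cdots w_n)^{1/n}.\end{equation}
Here $\xi_i$ and $\zeta_i$ are the densities of the absolutely continuous parts of
$V_{\hat K_i}$ and $U_{\hat K_i}$, and the integrand is jointly homogeneous of
degree one in them. Hence $\e$ does not change when one $T\in SL(n)$ is applied to
all the bodies. The same is true of $\delta$, $D$, $Q$ and of the Hellinger
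distances between the cone measures.

\begin{proposition}\label{decomposition}
Let $K_i\in\Ks$ and $\phi_i\in Conc(0,\infty)$. Then, for all $i,j$,
$$0\le b_iD(\hat K_i)+\lambda_iQ(\hat K_i)\le1-\int w_i\le n\e,\qquad
\Hel(\mu_i,\mu_j)\le C\e .$$
\end{proposition}

\pf By (\ref{tangent}), and by $\lambda_i\le b_i$ at points where $\xi_i=0$,
$$w_i\le(1-b_i)\xi_i+b_i\zeta_i-\lambda_i\big(\sqrt{\xi_i}-\sqrt{\zeta_i}\big)^2 .$$
So $w_i\omega\le\mu_i$. The singular part of $V_{\hat K_i}$ enters $\mu_i$ with the
factor $1-b_i\ge\lambda_i$, and therefore
$\mu_i(\Sp)-\int w_i\ge\lambda_iQ(\hat K_i)$. As $\mu_i(\Sp)=1-b_iD(\hat K_i)$, the
first two inequalities follow. Also
\begin{equation}\label{muw}\Hel(\mu_i,w_i\omega)\le\mu_i(\Sp)-\int w_i\le1-\int w_i .\end{equation}
The arithmetic-geometric mean inequality for the numbers $\sqrt{w_iw_j}$, $i<j$,
gives Kober's inequality \cite{Ko},
$$\frac1n\sum_iw_i-(w_1\cdots w_n)^{1/n}\ge\frac1{n(n-1)}\sum_{i<j}\big(\sqrt{w_i}-\sqrt{w_j}\big)^2 .$$
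Integrating and using (\ref{normalized}), we find
$$\e\ge\frac1n\sum_i\Big(1-\int w_i\Big)+\frac1{n(n-1)}\sum_{i<j}\Hel(w_i\omega,w_j\omega).$$
All terms on the right are nonnegative. The remaining claims follow from this,
(\ref{muw}) and the triangle inequality.\epf

\section{Stability inequalities}

Theorem \ref{main} rests on three propositions. The first brings one body close to
the ball in the sense of $N$. The second shows that the other bodies are then close
to the same ball. The third converts integral estimates into uniform ones.

\vskip 1mm The first proof uses spherical harmonics in the spirit of Fuglede
\cite{Fu}, and the isotropic position as in \cite{Bo,BPS}. A body near the ball
need not be near it in $C^2$, so we replace the second variation by a one-sided
estimate that involves only finitely many harmonics.

\begin{proposition}\label{santalo}
Let $K\in\Ks$ and $|K|=|\B|$. There is $T\in SL(n)$ such that $TK$ is $n^2$-round
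and $N(TK)\le C\,D(K)$.
\end{proposition}

\pf Suppose first that the centroid of $K$ is the origin. After a map in $SL(n)$,
the matrix $\int_Kz\otimes z\,dz$ is a multiple of the identity. Then
$r\B\subset K\subset nr\B$ for some $r>0$ \cite[Theorem 4.1]{KLS}, so $K$ is
$n$-round. We omit $K$ from the notation and put
$\eta=\max\{\|u\|_\infty,\|v\|_\infty\}$. The bodies normalized in this way form a
compact set, on which $N$ is bounded, and on which $D$ is continuous and vanishes
only at $\B$. It therefore suffices to prove $N\le CD$ when $\eta$ is smaller than
a constant depending on $n$.

Write $v=\sum_{j\ge0}v_j$, where $-\Delta v_j=j(j+n-2)v_j$. The conditions on the
volume, the centroid and the second moments say that $\int(e^{(n+j)v}-1)Y=0$ for
every spherical harmonic $Y$ of degree $j=0,1,2$. Hence
\begin{equation}\label{low}\|v_j\|_2\le C\|v\|_2^2\le C\eta\|v\|_2,\qquad j=0,1,2 .\end{equation}

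Let $k\ge3$ be an integer to be chosen, and let $q=\sum_{j\le k}v_j$. Then
$\|q\|_{C^3}\le C_k\|v\|_2\le C_k\eta$, where $C_k$ depends on $n$ and $k$. For
small $\eta$, the map $\Psi(y)=(y+\nabla q(y))/|y+\nabla q(y)|$ is a
diffeomorphism of $\Sp$ with Jacobian $1+\Delta q+O(\|q\|_{C^2}^2)$. Its inverse
has Jacobian $1-\Delta q+O(\|q\|_{C^3}^2)$. Since
$-\int v\Delta q=\|\nabla q\|_2^2$, a change of variables gives
$$\int v\circ\Psi\ge\int v+\|\nabla q\|_2^2-C_k\eta\|v\|_2^2 .$$
The point $\rho(\Psi(y))\Psi(y)$ lies in $K$, and
$\langle\Psi(y),y\rangle=(1+|\nabla q(y)|^2)^{-1/2}$. So
$u\ge v\circ\Psi-\frac12|\nabla q|^2$, and consequently
\begin{equation}\label{middle}G\ge\tfrac12\|\nabla q\|_2^2-C_k\eta\|v\|_2^2 .\end{equation}
We use (\ref{low}) for $j\le2$, (\ref{middle}) for $3\le j\le k$, and (\ref{grad})
for $j>k$:
$$\|v\|_2^2\le C\eta^2\|v\|_2^2+\frac{\|\nabla q\|_2^2}{3(n+1)}+\frac{\|\nabla v\|_2^2}{k^2}
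\le\Big(\frac2{3(n+1)}+\frac C{k^2}\Big)G+C_k\eta\|v\|_2^2 .$$
Fix $k=k(n)$ so that the bracket is at most $\frac2{3n}$. As
$\|u\|_2^2\le\|v\|_2^2+2\eta G$, both $\|u\|_2^2$ and $\|v\|_2^2$ are at most
$(\frac2{3n}+C\eta)G$ for small $\eta$. In particular $N\le CG$. By
(\ref{identity}),
$$D\ge ne^{-n\eta}G-n^2(1+C\eta)\|u\|_2^2\ge\Big(\frac n3-C\eta\Big)G ,$$
which proves $N\le CD$ for small $\eta$.

If the Santal\'o point of $K$ is the origin, put $a=(1-D(K))^{-1/n}$. Then
$L=aK^\circ$ has centroid at the origin and volume $|\B|$, and $D(L)=D(K)$. After
a map in $SL(n)$, the body $L$ is $n$-round and $N(L)\le CD(K)$. Then
$1\le a\le n$, and so $\log a\le CD(K)$. Hence $K=aL^\circ$ is $n^2$-round and
$N(K)\le2N(L)+4\log^2a\le CD(K)$.\epf

The next proof is a quantitative form of Firey's idea \cite{Fi} of combining the
isoperimetric and the Blaschke--Santal\'o inequalities to recognize a ball from its
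cone-volume measure. No assumption is made on the linear position of $K$.

\begin{proposition}\label{comparison}
There are $\eta_0\in(0,1)$ and $C$, depending only on $n$, with the following
property. Let $K,L\in\Ks$ have volume $|\B|$, let $L$ be $n^2$-round, and let
$\beta,\beta'\in[0,1]$ and $0\le\eta\le\eta_0$. If
$$N(L)\le\eta,\qquad\beta D(K)\le\eta,\qquad\Hel\big(\mu_K^\beta,\mu_L^{\beta'}\big)\le\eta,$$
then $K$ is $C$-round and $N(K)\le C\eta$.
\end{proposition}

\pf Write $\mu=\mu_K^\beta$ and $\mu'=\mu_L^{\beta'}$. Both have mass at most $1$.
By (\ref{grad}) and (\ref{normal}),
\begin{equation}\label{Lclose}
\|\nu_L-\mathrm{id}\|_2+\|\rho_L^n-1\|_2+\|h_L^{-n}-1\|_2\le C\sqrt\eta .
\end{equation}

\noindent\emph{Step 1: $K$ is $C$-round.} By Proposition \ref{santalo} and the
polar decomposition, $K=AM$, where $M$ is $n^2$-round and, in a suitable
orthonormal basis, $A=\mathrm{diag}(a_1,\dots,a_n)$ with $0<a_1\le\dots\le a_n$
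and $\det A=1$. The integral $\int|x_1|\,dS_M$ is twice the volume of a hyperplane
projection of $M$. So roundness gives $\int|x_1|\,d\mu_M^\beta\ge2c_1$ for some
$c_1=c_1(n)>0$, and hence $\mu_M^\beta\{|x_1|\ge c_1\}\ge c_1$. The map
$x\mapsto A^{-1}x/|A^{-1}x|$ sends this set into $\{|x_n|\le a_1/(c_1a_n)\}$. Thus
$$\mu\{|x_n|\le a_1/(c_1a_n)\}\ge c_1 .$$
On the other hand, by (\ref{hel}), (\ref{polar}), (\ref{Lclose}) and Chebyshev's
inequality, for every $s>0$,
$$\mu\{|x_n|\le s\}\le3\sqrt\eta+C\omega\{|x_n|\le2s\}+C\omega\{|\nu_L(x)-x|>s\}
\le3\sqrt\eta+Cs+C\eta/s^2 .$$
Choose $s=s(n)$, and then $\eta_0$, so that the right side is less than $c_1$. Then
$a_1/a_n>c_1s$, and $K$ is $C$-round.

\vskip 1mm\noindent\emph{Step 2: a test function.} Write $N=N(K)$, $D=D(K)$ and
$F=1/h_K-1$. Then $|F|$ is comparable to $|u_K|$. The isoperimetric inequality
gives $\int F\,dV_K=S_K(\Sp)/(n|\B|)-1\ge0$. Jensen's inequality gives
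$\int F\,dU_K\ge(1-D)^{1+1/n}-(1-D)\ge-D$. So $\int F\,d\mu\ge-\eta$. By
(\ref{normal}) we have $|u_K\circ\nu_K|\le|v_K|+|\nabla v_K|$. Hence (\ref{polar})
and (\ref{grad}) show that $\int F^2d\mu\le CN$, and (\ref{hel}) yields
\begin{equation}\label{Flower}\int F\,d\mu'\ge-C\big(\eta+\sqrt{\eta N}\big).\end{equation}

If $h_K$ is differentiable at $x\in\Sp$, then $h_K(x)x+\nabla h_K(x)\in K$. So for
every $y\in\Sp$ we have
$h_K(x)-h_K(y)\le\frac12h_K(x)|x-y|^2+|\nabla h_K(x)||x-y|$, and therefore
$$F(y)\le F(x)+C|x-y|^2+C|\nabla u_K(x)|\,|x-y| .$$
Take $y=\nu_L(x)$, multiply by $\rho_L^n(x)$ and integrate. By (\ref{polar}),
(\ref{Lclose}), (\ref{grad}) and the Cauchy--Schwarz inequality,
$\int F\,dV_L\le\int F+C(\eta+\sqrt{\eta N})$. By (\ref{Lclose}) the same bound
holds for $\int F\,dU_L$. Comparing with (\ref{Flower}), we get
\begin{equation}\label{meanF}-\int F\le C\big(\eta+\sqrt{\eta N}\big).\end{equation}

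\noindent\emph{Step 3: conclusion.} Since $F>-1$ and $n\ge2$, we have
$h_K^{-n}=(1+F)^n\ge1+nF+F^2$. Integration gives $D+\|F\|_2^2\le-n\int F$. With
(\ref{DN}) and (\ref{meanF}) this shows $N\le C(\eta+\sqrt{\eta N})$, and so
$N\le C\eta$.\epf

In the third proposition, a linear differential inequality bounds $h_K$ from
above, and polarity gives the bound from below. The exponent $\frac2{n-1}$ has a
counterpart in the Alexandrov estimates of Jin, Tu and Xiong \cite{JTX} for the
Monge--Amp\`ere equation, which are not used here.

\begin{proposition}\label{uniform}
If $K$ is $R$-round, then
$$\|u_K\|_\infty\le C\,\Theta_{n+2}\big(N(K)\big)\qquad\text{and}\qquad
\|u_K\|_\infty\le C\,\Theta_n\big(N(K)+Q(K)\big).$$
\end{proposition}

\pf Roundness, $N$ and $Q$ are invariant under polarity (see (\ref{Qdual})), and
$\min u_K=-\max u_{K^\circ}$. So it suffices to bound $z=h_K-1$ from above. By
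(\ref{grad}), $\|z\|_{H^1}^2\le CN$. Let $g=\max\{1-f_K,0\}$. Then $0\le g\le1$ and
$$g\le2\big|\sqrt{f_K}-1\big|\le2h_K^{-1/2}\big|\sqrt{h_Kf_K}-h_K^{-n/2}\big|
+2\big|h_K^{-(n+1)/2}-1\big| .$$
Hence $\|g\|_2^2\le C(N+Q)$.

Put $d=n-1$. By convexity, the distribution $\Delta h_K+d\,h_K$ is a nonnegative
measure. The density of its absolutely continuous part is the trace of the positive
semidefinite $d\times d$ matrix $\nabla^2h_K+h_KI$, which exists almost everywhere
in the sense of Alexandrov and has determinant $f_K$ (see \cite{H1,Sch}). This
trace is at least $d\,f_K^{1/d}\ge d\,(1-g)$. Thus $(\Delta+d)z\ge-d\,g$ in the
sense of distributions.

Let $P_t=e^{t\Delta}$ be the heat semigroup on $\Sp$. Its kernel $p_t$ is positive
and satisfies $p_t(x,x)\le C\max\{1,t^{-d/2}\}$ \cite{Da}. We have
$\partial_t(e^{td}P_tz)\ge-d\,e^{td}P_tg$, and so
\begin{equation}\label{heat}z\le C|P_Tz|+C\int_0^TP_tg\,dt,\qquad0<T\le1 .\end{equation}
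For $0<\tau\le1$ let $I_m(\tau)=\int_\tau^2s^{(3-m)/2}ds$. Expanding in spherical
harmonics and using the Cauchy--Schwarz inequality, we get
$$|P_\tau z(x)|^2\le\|z\|_{H^1}^2\int_0^\infty e^{-s}p_{2\tau+s}(x,x)\,ds\le CN\,I_{n+2}(\tau).$$
So (\ref{heat}) with $T=\tau$, together with $g\le1$, gives
\begin{equation}\label{sup1}z\le C\Big(\tau+\sqrt{N\,I_{n+2}(\tau)}\Big).\end{equation}
Next take $T=1$. We have $|P_1z|\le C\|z\|_2$, $\int_0^\tau P_tg\,dt\le\tau$, and
$$\Big(\int_\tau^1P_tg(x)\,dt\Big)^2\le\|g\|_2^2\int_\tau^1\!\!\int_\tau^1p_{s+t}(x,x)\,ds\,dt
\le C\|g\|_2^2\,I_n(\tau).$$
Since $I_n(\tau)\ge c$, it follows that
\begin{equation}\label{sup2}z\le C\Big(\tau+\sqrt{(N+Q)\,I_n(\tau)}\Big).\end{equation}
Now $I_m(\tau)$ is bounded for $m\le4$, equals $\log(2/\tau)$ for $m=5$, and is at
most $C\tau^{(5-m)/2}$ for $m\ge6$. So for $0<\eta\le1$ the choice
$\tau=\eta^{2/(m-1)}$ gives $\tau+\sqrt{\eta I_m(\tau)}\le C\Theta_m(\eta)$. Apply
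this with $\eta=N$ in (\ref{sup1}) and with $\eta=N+Q$ in (\ref{sup2}). The cases
$\eta=0$ and $\eta>1$ are trivial.\epf

We can now prove the main result. Recall $\e$ from (\ref{deficit}) and $b,\gamma$
from (\ref{bgamma}).

\begin{theorem}\label{main}
There are $c,C>0$, depending only on $n$, such that the following holds for all
$K_i\in\Ks$ and $\phi_i\in Conc(0,\infty)$.

\noindent (i) If $b>0$ and $\e\le cb$, then $\delta\le C\,\Theta_{n+2}(\e/b)$,
and some $E\in\mathcal E$ satisfies $|\hat K_i\triangle E|\le C\sqrt{\e/b}$ for
all $i$.

\noindent (ii) If $\gamma>0$ and $\e\le c\gamma$, then
$\delta\le C\,\Theta_n(\e/\gamma)$.
\end{theorem}

\pf (i) We may assume $b_1=b$. By Proposition \ref{decomposition},
$D(\hat K_1)\le n\e/b$. Apply to all the bodies the map that Proposition
\ref{santalo} provides for $\hat K_1$. Then $\hat K_1$ is $n^2$-round and
$N(\hat K_1)\le C\e/b$. By Proposition \ref{decomposition}, the hypotheses of
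Proposition \ref{comparison} hold for $K=\hat K_j$, $L=\hat K_1$, $\beta=b_j$,
$\beta'=b_1$ and $\eta=C\e/b$, provided $c$ is small. Hence every $\hat K_j$ is
$C$-round and
\begin{equation}\label{allN}N(\hat K_j)\le C\e/b .\end{equation}
The bound for $\delta$ follows from Proposition \ref{uniform}. Also
$|\hat K_j\triangle\B|=|\B|\int|\rho_{\hat K_j}^n-1|\le C\sqrt{\e/b}$.

\vskip 1mm\noindent (ii) Let $\lambda=\lambda_l$ be the largest of the
$\lambda_i$, and write $U_j=U_{\hat K_j}$. As $\gamma\le\lambda\le b$, we may use
the position from (i) and the estimate (\ref{allN}). It gives
$\Hel(U_j,\omega)\le C\e/\lambda$ for all $j$. By Proposition \ref{decomposition},
$\Hel(\mu_j,\mu_l)\le C\e$ and $\Hel(\mu_l,U_l)\le Q(\hat K_l)\le n\e/\lambda$. The
triangle inequality along the chain $\mu_j,\mu_l,U_l,\omega,U_j$ yields
$\Hel(\mu_j,U_j)\le C\e/\lambda$. For $\xi,\zeta\ge0$, not both zero, and
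$\beta\in[0,1)$,
$$\Big|\sqrt{(1-\beta)\xi+\beta\zeta}-\sqrt\zeta\Big|
=\frac{(1-\beta)|\xi-\zeta|}{\sqrt{(1-\beta)\xi+\beta\zeta}+\sqrt\zeta}
\ge\frac{1-\beta}2\,\big|\sqrt\xi-\sqrt\zeta\big| .$$
So $(1-b_j)^2Q(\hat K_j)\le4\Hel(\mu_j,U_j)$, and we arrive at
\begin{equation}\label{allQ}
N(\hat K_j)+Q(\hat K_j)+\Hel(V_{\hat K_j},\omega)\le C\e/\gamma .
\end{equation}
Proposition \ref{uniform} finishes the proof.\epf

\noindent{\bf Remark.} Some smallness condition on $\e$ is needed, because $\e\le1$
while $\delta$ is unbounded even for tuples of ellipsoids. For homogeneous $\phi_i$,
the quotient of the two sides in \cite[Theorem 3.2(ii)]{Ye} is $(1-\e)^n$, so that
inequality is sharpened too.

\begin{theorem}\label{twosided}
Let $K_i\in\Ks$, $\phi_i\in Conc(0,\infty)$ and
$\mathcal H=\inf_{E\in\mathcal E}\sum_i\Hel(V_{\hat K_i},V_E)$. Then
$\e\ge c\gamma\,\mathcal H$. If each $\phi_i$ is $C^2$ near $t_i$, then also
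$\e\le C'\mathcal H$, where $C'$ depends only on $n$ and the $\hat\phi_i$.
\end{theorem}

\pf For the lower bound we may assume $\gamma>0$. It follows from (\ref{allQ}) if
$\e\le c\gamma$, and from $\mathcal H\le2n$ otherwise.

For the upper bound, by $SL(n)$ invariance it suffices to show $\e\le C'\eta$ for
$\eta=\sum_i\Hel(V_{\hat K_i},\omega)$. As $\e\le1$, we may assume
$\eta\le\eta_0$. Proposition \ref{comparison}, with $L=\B$ and $\beta=0$, shows
that $\hat K_i$ is $C$-round and $N(\hat K_i)\le C\eta$. Hence
$\int(\sqrt{\zeta_i}-1)^2\le C\eta$, and $\int\zeta_i\ge1-C\eta$ by (\ref{DN}).
Moreover
$$\int\big(\sqrt{\xi_i}-1\big)^2+\Big(1-\int\xi_i\Big)=\Hel(V_{\hat K_i},\omega)\le\eta,$$
and both terms on the left are nonnegative. Finally, pointwise,
$$(w_1\cdots w_n)^{\frac1n}\ge\frac1n\sum_i\big((1-b_i)\xi_i+b_i\zeta_i\big)
-C'\sum_i\Big[\big(\sqrt{\xi_i}-1\big)^2+\big(\sqrt{\zeta_i}-1\big)^2\Big].$$
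When all $\xi_i,\zeta_i$ are near $1$, this is Taylor's formula, since
$b_i=\hat\phi_i'(1)$. Elsewhere the right side is negative if $C'$ is large. Now
integrate and use (\ref{normalized}).\epf

For an arbitrary convex body with the origin in its interior and $p>-n$, we use the
standard definition
$$as_p(K)=\int_{\partial K}\Big(\frac{\kappa(y)}{\langle y,\nu(y)\rangle^{n+1}}\Big)^{\frac p{n+p}}
\langle y,\nu(y)\rangle\,dy\in[0,\infty],$$
where $\kappa$ is the generalized Gauss curvature and $\nu$ is the outer normal.
For $p>0$ it equals $as(\phi,K;\cdots;\phi,K)$ with $\phi(t)=t^{p/(n+p)}$
\cite{H1}, \cite[Theorem 5]{Lud}.

\begin{corollary}\label{single}
Let $K\in\Ks$.

\noindent (i) If $|K||K^\circ|=(1-\e)|\B|^2$, then
$\log d_{BM}(K,\B)\le C_n\Theta_{n+2}(\e)$, and
$|\hat K\triangle E|\le C_n\sqrt\e$ for some $E\in\mathcal E$.

\noindent (ii) If $p>-n$, $p\ne0$ and $|as_p(K)/as_p(B_K)-1|\le\e$, then
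$\log d_{BM}(K,\B)\le C_{n,p}\Theta_n(\e)$.
\end{corollary}

\pf We may assume $|K|=|\B|$ and, by Proposition \ref{santalo}, that $K$ is
$n^2$-round with $N(K)\le CD(K)$. Then (i) follows from Proposition \ref{uniform}
and $|K\triangle\B|\le C\|v_K\|_2$. For (ii) it is enough to show
$D(K)+Q(K)\le C_{n,p}\,\e$. If $p>0$, this is Proposition \ref{decomposition} with
all bodies equal to $K$. If $-n<p<0$, then $r=p/(n+p)<0$, and convexity gives
$s^r\ge1+2r(\sqrt s-1)$. Integrating over $\partial K$, we obtain
$$\frac{as_p(K)}{n|\B|}-1\ge2|r|\Big(1-\frac{as_n(K)}{n|\B|}\Big)=|r|\big(D(K)+Q(K)\big),$$
as required.\epf

\section{Optimality and equality cases}

The exponent $\frac12$ for the symmetric difference in the Blaschke--Santal\'o
inequality was shown to be optimal in \cite{BPS}. We now show that the functions
$\Theta_{n+2}$ and $\Theta_n$ cannot be improved, even for smooth symmetric bodies
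of revolution.

\begin{theorem}\label{optimal}
Fix $n\ge2$, functions $\phi_i\in Conc(0,\infty)$ and numbers $t_i>0$. For a body
$K$, let $\e(K)$ be the deficit (\ref{deficit}) of the dilates $K_i$ of $K$ with
$(|\B|/|K_i|)^2=t_i$. Let the pair $(\mathcal D,m)$ be one of the following:

\noindent (a) $\mathcal D(K)=D(K)$ and $m=n+2$;

\noindent (b) $\mathcal D(K)=\e(K)$ and $m=n+2$, where all $\hat\phi_i$ agree near
$1$ with one affine function;

\noindent (c) $\mathcal D(K)=\e(K)$ and $m=n$, where each $\phi_i$ is $C^2$ near
$t_i$;

\noindent (d) $\mathcal D(K)=|as_p(K)/as_p(B_K)-1|$ and $m=n$, where $p>-n$.

\noindent Then there are $c'>0$ and a sequence of origin-symmetric $C^2_+$ bodies
of revolution $K$, none of them an ellipsoid, along which $K\to\B$,
$\mathcal D(K)\to0$ and
$$\log d_{BM}(K,\B)\ge c'\,\Theta_m\big(\mathcal D(K)\big).$$
\end{theorem}

\pf In this proof, constants may also depend on the $\hat\phi_i$ or on $p$. Let
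$\psi$ be a smooth even function on $\Sp$ with small $C^2$ norm. Then $e^\psi$ is
the support function of an origin-symmetric body $M$ of class $C^2_+$. Since
$-\log\cos\theta\ge\theta^2/2$ and $|\nabla^2\psi|\le\frac12$,
\begin{align*}
\psi(x)\ge v_M(x)&=\min_{\langle x,y\rangle>0}\big(\psi(y)-\log\langle x,y\rangle\big)\\
&\ge\psi(x)+\min_{\theta\ge0}\Big(\frac{\theta^2}4-|\nabla\psi(x)|\theta\Big)
=\psi(x)-|\nabla\psi(x)|^2 .
\end{align*}
Hence $K=\hat M=e^{-a}M$ with $|a|\le C\|\psi\|_{H^1}$, and (\ref{DN}) gives
$D(K)\le CG(K)\le C\|\psi\|_{H^1}^2$. The function $s=1/(f_Kh_K^{n+1})$ satisfies
$$1/s=e^{2n(\psi-a)}\det\big(I+\nabla^2\psi+\nabla\psi\otimes\nabla\psi\big).$$
So $\|s-1\|_\infty\le C\|\psi\|_{C^2}$ and $\|s-1\|_2\le C\|\psi\|_{H^2}$. In cases
(b)--(d) we have $\mathcal D(K)=|1-\int\Phi(s)\,dV_K|$, where
$\Phi=\prod_i\hat\phi_i^{1/n}$ or $\Phi(s)=s^{p/(n+p)}$. Also
$\int(s-1)\,dV_K=-D(K)$. By Taylor's formula,
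\begin{equation}\label{taylor}\mathcal D(K)\le|\Phi'(1)|\,D(K)+C\|s-1\|_2^2,\end{equation}
and the last term is absent in case (b). Put $k=1$ in cases (a), (b), and $k=2$ in
cases (c), (d). Then $m=n+4-2k$ and $\mathcal D(K)\le C\|\psi\|_{H^k}^2$.

Fix $x_0\in\Sp$ and a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on
$[0,\frac12]$ and $0$ on $[1,\infty)$. For $j\ge1$ let
$\chi_j(x)=\chi(2^j\operatorname{dist}(x,\{\pm x_0\}))$, with the geodesic
distance. For $l=0,1,2$,
$$\|\nabla^l\chi_j\|_\infty\le C2^{jl},\qquad\|\nabla^l\chi_j\|_2^2\le C2^{j(2l-n+1)},$$
and for $l\ge1$ the functions $\nabla^l\chi_j$ are supported in non-overlapping
annuli. Let $\alpha>0$ be a small constant, let $J$ be a large integer, put
$r=2^{-J}$, and choose $\psi$ as follows:
$$\begin{array}{c|c|c|c}
&\psi&\psi(x_0)&\|\psi\|_{H^k}^2\\ \hline
m\le4&\alpha r^2\chi_1&\alpha r^2&\le Cr^4\\
m=5&\alpha r^2(\chi_1+\dots+\chi_J)&\alpha r^2J&\le Cr^4J\\
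m\ge6&\alpha r^2\chi_J&\alpha r^2&\le Cr^{m-1}
\end{array}$$
In the middle row $n-1=2k$. There the derivatives of order $k$ are estimated by
orthogonality, and the lower order terms by a geometric series. In each row
$\|\psi\|_{C^2}\le C\alpha$. As $J\to\infty$, we have $K\to\B$,
$\mathcal D(K)\to0$ and $\psi(x_0)\ge c\,\Theta_m(\mathcal D(K))$.

It remains to compare $\psi(x_0)$ with $\ell=\log d_{BM}(M,\B)$, which is small.
Since $M$ is symmetric, some origin-symmetric ellipsoid $E$ satisfies
$|\log h_E-\psi|\le\ell$ on $\Sp$. The function $\psi$ vanishes on a fixed open
band around the equator, so the quadratic form $h_E^2(x)-|x|^2$ is at most $C\ell$
in absolute value there. All norms on the space of quadratic forms are equivalent,
so such a bound holds on all of $\Sp$. Evaluating at $x_0$ gives
$0<\psi(x_0)\le C\ell$.\epf

\noindent{\bf Remark.} Cases (a) and (d) show that Corollary \ref{single} is
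optimal. Case (c) shows that Theorem \ref{main}(ii) is optimal for each choice of
$C^2$ functions to which it applies, and in particular for all mixed $p$-affine
surface areas with $p>0$. Case (b), for example with
$\hat\phi_i(s)=\min\{2s,\frac{1+s}2,2\sqrt s\}$, shows that Theorem \ref{main}(i)
is the best estimate valid for all strictly increasing $\phi_i$. We do not
determine the best order for each individual function that has a corner at $t_i$,
or that has vanishing second derivative there without being affine nearby.

\begin{theorem}\label{equality}
Fix $\phi_i\in Conc(0,\infty)$ and $t_i>0$, and consider bodies $K_i\in\Ks$ with
$(|\B|/|K_i|)^2=t_i$. The following are equivalent.

\noindent (i) Some $\phi_i$ is not constant on any neighborhood of $t_i$.

\noindent (ii) $\e=0$ if and only if all $K_i$ are dilates of one origin-symmetric
ellipsoid.
\end{theorem}

\pf Dilates of one origin-symmetric ellipsoid always have $\e=0$, by $SL(n)$
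invariance. Assume (i), say for $i=1$. Since $\hat\phi_1$ is concave and
nondecreasing, $\hat\phi_1(s)<1$ for all $s<1$. Suppose $\e=0$. By Proposition
\ref{decomposition}, $\int w_1=1$, and $b_jD(\hat K_j)=0$ and $\mu_j=\mu_1$ for all
$j$. If $b_1>0$, then $D(\hat K_1)=0$. If $b_1=0$, then $w_1\le\xi_1$ and
$\int\xi_1\le1$, so $w_1=\xi_1$ almost everywhere. This forces $\zeta_1\ge\xi_1$
almost everywhere. Hence $1-D(\hat K_1)=\int\zeta_1\ge1$, and again
$D(\hat K_1)=0$. After a map in $SL(n)$ we therefore have $\hat K_1=\B$.
Proposition \ref{comparison} with $\eta=0$ gives $\hat K_j=\B$ for all $j$.

If (i) fails, then all $\hat\phi_i$ equal $1$ near $1$. By (\ref{taylor}), the
bodies in case (b) of Theorem \ref{optimal} have deficit zero. They are not
ellipsoids, so (ii) fails.\epf

\end{document}
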